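\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{remark}[thm]{Remark}
\def\nat{{\mathbb N}}
\def\real{{\mathbb R}}
\def\C{{\mathcal C}}
\def\F{{\mathcal F}}
\def\T{{\mathcal T}}
\def\ep{\varepsilon}
\def\w{\omega}
\def\dist{\operatorname{dist}}
\def\spn{\operatorname{span}}

\begin{document}
\title{Uniformly convex universal spaces with a basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every modulus $\delta$ there is a uniformly convex Banach
space with a monotone basis which contains an isometric copy of every separable
space with modulus of convexity at least $\delta$. In particular every separable
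uniformly convex space embeds into a uniformly convex space with a basis. This
answers a question of E.~Odell and Th.~Schlumprecht. We also construct a
sequence of superreflexive spaces with monotone bases such that each separable
superreflexive space is isometric to a subspace of one of them.
\end{abstract}

\maketitle

\section{Introduction}

E.~Odell and Th.~Schlumprecht \cite{OS}, building on work of S.~Prus \cite{P},
solved a problem of J.~Bourgain \cite{B} by finding a separable reflexive space
into which all separable superreflexive spaces embed isomorphically. Their
method is to embed a given space into a reflexive space with a finite
dimensional decomposition (FDD) whose block sequences satisfy upper and lower
estimates. Such estimates say nothing about the geometry inside the blocks, so
superreflexivity may be lost. Their paper closes by asking whether each
separable uniformly convex space embeds into a uniformly convex space with an
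FDD, or even with a basis.

The theorem of \cite{OS} has since been extended in several directions.
Reflexive universal spaces were obtained for classes of bounded Szlenk index
(\cite{OSZ}, \cite{C}) and, by P.~Dodos and V.~Ferenczi \cite{DF}, for all
analytic classes of separable reflexive spaces. Schlumprecht \cite{S} showed
that M.~Zippin's embedding into a space with a basis \cite{Z} can be made to
preserve the Szlenk index. The published result closest to ours is due to
O.~Kurka \cite{K1,K2}: some separable reflexive space contains every separable
superreflexive space isometrically. None of these results provides a
superreflexive target space.

We shall show that superreflexivity need not be lost, either in passing to a
space with a basis or in passing to a universal space. No single superreflexive
space contains all the spaces $\ell_p$, $1<p<\infty$, but countably many target
spaces are enough.

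\begin{thm}\label{universal}
There is a sequence $(U_n)$ of superreflexive spaces with monotone bases such
that every separable superreflexive space is isometric to a subspace of
some $U_n$.
\end{thm}

The space $(\sum U_n)_{\ell_2}$ is separable and reflexive, so this contains
the solution of Bourgain's problem as well as Kurka's isometric version. We
obtain it by determining exactly which classes have a superreflexive, or a
uniformly convex, separable isometrically universal space.

All spaces are real, and $B_X$ and $S_X$ are the unit ball and sphere of $X$.
By choosing representatives of the isometry types we treat classes of separable
spaces as sets. The modulus of convexity of $X$ is
$$\delta_X(\ep)=\inf\{1-\|x+y\|/2 : x,y\in B_X,\ \|x-y\|\ge\ep\}.$$

\begin{defn}
A family $\C$ of Banach spaces is {\em equi-convex} if
$\inf_{X\in\C}\delta_X(\ep)>0$ for all $\ep\in(0,2]$. It is {\em uniformly
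superreflexive} if, for some $C<\infty$ and some equi-convex family $\C'$, each
member of $\C$ is $C$-isomorphic to a member of $\C'$.
\end{defn}

\begin{thm}\label{mainthm}
Let $\C$ be a class of separable Banach spaces.
\begin{itemize}
\item[{a)}] $\C$ is uniformly superreflexive if and only if some superreflexive
space with a monotone basis contains an isometric copy of every member of $\C$.
\item[{b)}] $\C$ is equi-convex if and only if some uniformly convex space with
a monotone basis contains an isometric copy of every member of $\C$.
\end{itemize}
\end{thm}

Part b), for a class with one member, answers the question from \cite{OS} in
its stronger form, and with an isometric embedding. To deduce
Theorem~\ref{universal}, apply a) to the class $\C_n$ of separable spaces which
are $n$-isomorphic to a space with modulus of convexity at least $(\ep/2)^n/n$.
By G.~Pisier's renorming theorem \cite{Pi1} each separable superreflexive space
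belongs to some $\C_n$.

For a single space we can also preserve the power types of the moduli. This
gives a local counterpart of the characterization by tree estimates in
\cite{OS}.

\begin{defn}
Let $1<q\le2\le p<\infty$. We call $X$ a {\em $(p,q)$-space} if it has an
equivalent norm with modulus of convexity of power type $p$ and an equivalent
norm with modulus of smoothness of power type $q$.
\end{defn}

\begin{thm}\label{power}
For a separable Banach space $X$ and $1<q\le2\le p<\infty$ these three
conditions are equivalent.
\begin{itemize}
\item[{a)}] $X$ is a $(p,q)$-space.
\item[{b)}] $X$ embeds isomorphically into a $(p,q)$-space with a basis.
\item[{c)}] Some $(p,q)$-space with a basis has a quotient isomorphic to $X$.
\end{itemize}
\end{thm}

A preprint of E.~Tokarev \cite{T} claims a version of Theorem~\ref{mainthm}~a)
for isomorphic embeddings and without bases. Its argument takes
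$(B_1\oplus_2B_2)/\{(a,-a):a\in A\}$ to be an isometric amalgam of $B_1$ and
$B_2$ over a common subspace $A$. However, the natural maps into this quotient
need not be multiples of isometries. For two Euclidean planes sharing a line,
they multiply norms by $2^{-1/2}$ on the line and preserve norms on its
orthogonal complements. We make no use of \cite{T}.

\section{The Proof}

The proof has three parts. We first embed each space into a superreflexive
space with a basis. We then place all these bases along the branches of one
tree and show that the resulting space is superreflexive. Finally we renorm
that space. We rely on the following known results; \cite{Pi2} is a general
reference for superreflexivity.

\begin{itemize}
\item[(A)] (\cite{E}, \cite{Pi1}) A space is superreflexive if and only if its
dual is, and if and only if it has an equivalent uniformly convex norm. That
norm can be chosen with modulus of power type $p$ for some $2\le p<\infty$,
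which means that for some $c>0$ and all $x,y$,
\begin{equation}\label{pconvex}
\Big\|\frac{x+y}2\Big\|^p+c\|x-y\|^p\le\frac{\|x\|^p+\|y\|^p}2 .
\end{equation}
\item[(B)] (\cite{D}, \cite{F}) Let $1<r<\infty$. The $\ell_r$-sum of an
equi-convex family is uniformly convex, and $L_r(X)$ is uniformly convex if $X$
is. If $X$ is a $(p,q)$-space and $q\le r\le p$, then $L_r(X)$ is a
$(p,q)$-space.
\item[(C)] (\cite{GG}, \cite{J2}) If $X$ is superreflexive, there are
$1<q\le p<\infty$ and $C_0<\infty$ so that every finite monotone basic sequence
$(x_i)$ in $X$ satisfies
$$C_0^{-1}\Big(\sum\|x_i\|^p\Big)^{1/p}\le\Big\|\sum x_i\Big\|
\le C_0\Big(\sum\|x_i\|^q\Big)^{1/q}.$$
\item[(D)] (\cite{J1}, \cite{SS}, \cite{JS}) If $X$ is not superreflexive, then
for all $M\in\nat$ and $\ep>0$ there are $x_1,\dots,x_M\in B_X$ with
$\|\sum_{i\le j}x_i-\sum_{i>j}x_i\|>M-\ep$ for $1\le j\le M$.
\item[(E)] (Grothendieck, see \cite[Theorem 1.e.15]{LT}) A separable reflexive
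space with the approximation property has the metric approximation property.
\item[(F)] (\cite{GH}) A superreflexive space with a basis has an equivalent
uniformly convex norm in which the given basis is monotone.
\end{itemize}

By (A) and (B), for any fixed $1<r<\infty$, a family is uniformly
superreflexive exactly when its $\ell_r$-sum is superreflexive. Hence uniform
superreflexivity is preserved on passing to subspaces, quotients, duals,
uniformly isomorphic copies, $\ell_r$-sums and the spaces $L_r(X)$, and under
finite unions of families.

The first part of the proof is summarized in the next theorem.

\begin{thm}\label{central}
Let $\C$ be a uniformly superreflexive class of separable infinite dimensional
spaces. Each $X\in\C$ is isometrically a subspace of a space $W_X$ with a
monotone basis, with partial sum projections $(P_m)$, in such a way that
\begin{itemize}
\item[{a)}] the family $(W_X)_{X\in\C}$ is uniformly superreflexive;
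\item[{b)}] $\|P_m|_X\|<1$ for all $X\in\C$ and $m\in\nat$;
\item[{c)}] if $\C$ is equi-convex, then for every $\ep>0$ there is $\eta>0$ so
that for all $X\in\C$, $x\in B_X$ and $m\in\nat$,
$$\|P_mx\|>1-\eta\quad\text{implies}\quad\|x-P_mx\|<\ep .$$
\end{itemize}
\end{thm}

We begin by producing an FDD, working on the quotient side. The use of skipped
blocks of a Markushevich basis goes back to \cite{JR}. For its use, and that of
selections, in proofs of Zippin's theorem see \cite{S} and \cite{GMS}. The
point here is that the construction can be carried out inside $\ell_p(X)$.

\begin{prop}\label{fdd}
Let $X$ be a separable infinite dimensional Banach space satisfying
\eqref{pconvex}. There are a subspace $Z$ of $\ell_p(X)$, having an FDD whose
partial sum projections have norm at most $5$, and an operator $Q:Z\to X$ with
$\|Q\|\le1$ and $B_X\subseteq(1+2/c)^{1/p}Q(B_Z)$.
\end{prop}

\begin{proof}
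Let $(e_i,e_i^*)$ be a Markushevich basis of $X$ \cite[Section 1.f]{LT}. As $X$
is reflexive, $\spn(e_i)$ and $\spn(e_i^*)$ are norm dense in $X$ and $X^*$.
Given $0=m_0<m_1<\cdots$, put
$$D_kx=\sum_{i\le m_k}e_i^*(x)e_i,\qquad \Delta_k=D_k-D_{k-1},\qquad
\rho_k(x)=\dist(x,\ker D_k).$$
We choose the $m_k$ inductively so that for $k\ge1$:
\begin{itemize}
\item[{i)}] if $y\in D_kX$ and $D_{k+1}u=0$, then $\|y\|\le2\|y+u\|$;
\item[{ii)}] for each $x\in B_X$ there is $y\in D_{k+1}X$ with $D_ky=D_kx$ and
$\|y\|^p\le\rho_k(x)^p+2^{-k}$.
\end{itemize}
Both hold once $m_{k+1}$ is large. For i), finitely many norm one functionals
from $\spn(e_i^*)$ are $2$-norming for $D_kX$. For ii), the image of
$B_X\cap\spn(e_i)$ is dense in the ball of the finite dimensional space
$X/\ker D_k$. So for each $\theta<1$ the convex hull of a finite part of this
image contains $\theta$ times that ball.

For $n\ge1$ let $G_n=(D_{2n+1}-D_{2n-2})X$, and define the closed subspace
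$$Z=\{(x,w_1,w_2,\dots)\in\ell_p(X): w_n\in G_n\text{ and }
\Delta_{2n}w_n=\Delta_{2n}x\text{ for all }n\}.$$
Let $Q(x,w_1,w_2,\dots)=x$.

Let $x\in B_X$. Put $y_0=0$ and $r_0=0$. For $n\ge1$ put $r_n=\rho_{2n}(x)\le1$
and let $y_n$ be given by ii) with $k=2n$. The vectors $(y_n+y_{n-1})/2$ and
$x$ have the same image under $D_{2n-2}$, so $\|(y_n+y_{n-1})/2\|\ge r_{n-1}$.
By \eqref{pconvex}, $w_n=y_n-y_{n-1}$ satisfies
$$c\|w_n\|^p\le\tfrac12(r_n^p-r_{n-1}^p)+4^{1-n},$$
and hence $\sum\|w_n\|^p\le2/c$. Also $w_n\in G_n$ and
$\Delta_{2n}w_n=\Delta_{2n}y_n=\Delta_{2n}x$. Thus $(x,w_1,w_2,\dots)\in Z$,
and this vector has norm at most $(1+2/c)^{1/p}$.

For $z=(x,w_1,w_2,\dots)\in Z$ define
$$R_nz=\big(D_{2n-1}(x-w_n),w_1,\dots,w_{n-1},0,0,\dots\big).$$
The vector $\Delta_{2j}D_{2n-1}(x-w_n)$ equals $\Delta_{2j}x$ if $j<n$ and $0$
if $j\ge n$. So $R_n$ is a finite rank operator on $Z$. Since
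$\Delta_{2n}(x-w_n)=0$, condition i) gives
$\|D_{2n-1}(x-w_n)\|\le2\|x-w_n\|\le4\|z\|$, and therefore $\|R_n\|\le5$.
If $n\ge l$, then clearly $R_nR_l=R_l$. If $n<l$, then $D_{2n-1}w_l=0$, which
gives $R_nR_l=R_n$. The $R_n$ are distinct, as one sees from the vectors
$(x,0,0,\dots)$ with $x\in\Delta_{2n-1}X$.

It remains to show that $\bigcup_nR_nZ$ is dense. Since $Q$ is open, the
vectors $z=(x,w_1,w_2,\dots)\in Z$ with $x\in\spn(e_i)$ are dense in $Z$. For
such $z$ and all large $n$, the vector $(x,w_1,\dots,w_{n-1},0,\dots)$ lies in
$Z$ and is fixed by $R_n$. These vectors converge to $z$.
\end{proof}

A superreflexive space with an FDD need not have a basis \cite{Sz}, so we must
enlarge the space again. We use A.~Pe\l czy\'nski's device \cite{Pe} of
repeating each block many times. To keep superreflexivity we norm the repeated
block with two different exponents. The norm is then close to Euclidean on each
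single copy and close to the original norm on the diagonal.

\begin{prop}\label{basis}
Let $Z$ have an FDD with partial sum projections $(R_k)$, where $R_0=0$ and
$\|R_k\|\le K$. Let $1<q<p<\infty$ and let $\ep_k>0$ for $k\in\nat$. There are
a subspace $H$ of $\ell_2(L_q(Z)\oplus_2L_p(\ell_2))$, a basis of
$W=Z\oplus_2H$ whose partial sum projections satisfy $\|P_m\|\le37K$, and
integers $0=n_0<n_1<\cdots$ with the following properties.
\begin{itemize}
\item[{a)}] $P_{n_k}z=R_kz$ for $z\in Z$.
\item[{b)}] Let $\Gamma:W\to Z$ be the coordinate projection. If
$n_{k-1}<m\le n_k$, there is $t\in[0,1]$ so that for all $z\in Z$,
$$\|\Gamma P_mz-(1-t)R_{k-1}z-tR_kz\|\le\ep_k\|z\|.$$
\end{itemize}
\end{prop}

\begin{proof}
Fix $k$ and let $F_k=(R_k-R_{k-1})Z$. Choose a Euclidean norm $|\cdot|_2$ on
$F_k$ and $d<\infty$ with $|x|_2\le\|x\|\le d|x|_2$. Choose $M\in\nat$ with
$M^{1/q-1/p}\ge d$ and $2Kd/M\le\ep_k$, and norm $F_k^M$ by
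$$\|(x_1,\dots,x_M)\|^2=\Big(\frac1M\sum\|x_i\|^q\Big)^{2/q}
+\Big(\frac1M\sum|x_i|_2^p\Big)^{2/p}.$$
This space is isometric to a subspace of $L_q(Z)\oplus_2L_p(\ell_2)$.

List an orthonormal basis of the first copy of $F_k$, then one of the second
copy, and so on. A partial sum projection of this basis has the form
$$u=(x_1,\dots,x_M)\mapsto(x_1,\dots,x_j,Ox_{j+1},0,\dots,0),$$
where $0\le j<M$ and $O$ is an orthogonal projection. We have
$$M^{-1/q}\|Ox_{j+1}\|\le M^{-1/p}|Ox_{j+1}|_2\le\|u\|,$$
so this projection has norm at most $1+\sqrt2<3$.

The diagonal map $J:F_k\to F_k^M$ has norm at most $\sqrt2$, the mean
$\mu:F_k^M\to F_k$ has norm at most $1$, and $\mu J$ is the identity. Let
$H_k=\ker\mu$. The map $(x,h)\mapsto Jx+h$ from $F_k\oplus_2H_k$ onto $F_k^M$
has norm at most $2$, and its inverse $u\mapsto(\mu u,u-J\mu u)$ has norm at
most $3$. We thus obtain a basis of $F_k\oplus_2H_k$ with constant at
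most~$18$.

Let $H=(\sum H_k)_{\ell_2}$. Then $(F_k\oplus_2H_k)$ is an FDD of $W$ whose
partial sum projections have norm at most $K$. Concatenating the bases above
gives a basis of $W$ with constant at most $K+18\cdot2K$, and a) holds with
$n_k=\sum_{i\le k}\dim(F_i\oplus H_i)$. If $n_{k-1}<m\le n_k$, $z\in Z$ and
$x=(R_k-R_{k-1})z$, then
$$\Gamma P_mz=R_{k-1}z+\frac jMx+\frac1MOx,$$
with $j$ and $O$ depending only on $m$. Since $\|Ox\|\le2Kd\|z\|$, this
proves~b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{power}]
Subspaces and quotients of $(p,q)$-spaces are $(p,q)$-spaces, so each of b) and
c) implies a). Assume a), with $X$ infinite dimensional. If $p=q=2$, then $X$
has type $2$ and cotype $2$, so it is isomorphic to $\ell_2$ \cite{Kw}. Let
$q<p$. By Proposition~\ref{fdd}, $X$ is isomorphic to a quotient of a subspace
$Z$ of $\ell_p(X)$ with an FDD. In turn $Z$ is a quotient of the space $W$ of
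Proposition~\ref{basis}, which is a $(p,q)$-space by (B). This proves c).

By the duality between the two moduli, the dual of a $(p,q)$-space is a
$(q',p')$-space, where primes denote conjugate exponents. Applying c) to $X^*$
and taking adjoints gives b), because the dual of a reflexive space with a
basis has a basis.
\end{proof}

To make the embedding isometric and the basis monotone we pass to convex
combinations of projections, as in \cite{CK}, and realize these combinations as
averages in a Bochner space. The idea of spreading a space over infinitely many
coordinates, so as to leave room for later approximations, appears in
\cite{K1}.

\begin{proof}[Proof of Theorem~\ref{central}]
In this proof a constant is {\em uniform} if it depends only on $\C$.

Apply (A) to the $\ell_2$-sum of the spaces $X^*$, $X\in\C$. This gives
uniformly equivalent norms on them which satisfy \eqref{pconvex} with the same
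$p$ and $c$. Apply Proposition~\ref{fdd} and take adjoints. We find that each
$X\in\C$ is a subspace of a space $(Y,\|\cdot\|_*)$ with an FDD, where the FDD
constant is uniform, the spaces $Y$ are uniformly superreflexive, and
$\|x\|_X\le\|x\|_*\le C\|x\|_X$ on $X$ with $C$ uniform. Define
$$\|y\|_0=\inf_{x\in X}\big(\|x\|_X+\|y-x\|_*\big),\qquad
d(y)=\inf_{x\in X}\|y-x\|_0,\qquad \|y\|^2=\|y\|_0^2+d(y)^2.$$
From now on $Y$ carries the norm $\|\cdot\|$. It is uniformly equivalent to
$\|\cdot\|_*$ and extends the norm of $X$. For $x\in X$ and $y\in Y$ we have
$d((x+y)/2)=d(y)/2$, and therefore
\begin{equation}\label{near}
\Big\|\frac{x+y}2\Big\|^2\le\frac{\|x\|^2+\|y\|^2}2-\frac{d(y)^2}4 .
\end{equation}
Let $(Q_n)$ be the partial sum projections of the FDD, with $Q_0=0$, and let
$K$ be a uniform bound for their norms.

By (E) there are finite rank contractions $A_n$ on $Y$ tending strongly to the
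identity. The functions $(y,y^*)\mapsto y^*((Q_n-A_n)y)$ are continuous on the
weakly compact set $B_Y\times B_{Y^*}$. They are uniformly bounded and tend to
$0$ pointwise, hence weakly in $C(B_Y\times B_{Y^*})$. By Mazur's theorem there
are finite intervals $\{0\}=I_0<I_1<I_2<\cdots$ of integers and probabilities
$\lambda_j$ on $I_j$ so that
$$S_j=\sum_{n\in I_j}\lambda_j(n)Q_n\quad\text{satisfies}\quad
\|S_j\|\le1+2^{-j-1}.$$
Note that $S_0=0$ and $S_jS_{j+1}=S_j$. For $k\ge0$ put $\ep_k=1/(4(k+1))$.
Then
\begin{equation}\label{cesaro}
T_k=\frac1{k+1}\sum_{j=0}^kS_j\quad\text{satisfies}\quad\|T_k\|\le1-2\ep_k .
\end{equation}

Let $\tau$ be a nondecreasing integer valued step function on $[0,\infty)$
which on $[j,j+1)$ takes values in $I_j$ and has distribution $\lambda_j$. Put
$\tau_k(t)=\tau((k+1)t)$ for $t\in(0,1)$. Then $\tau_0=0$ and
$\tau_k\uparrow\infty$. Let $\mathbb E_k$ be conditional expectation with
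respect to the finite algebra generated by $\tau_0,\dots,\tau_k$ and the dyadic
intervals of length $2^{-k}$. On $Z=L_2((0,1);Y)$ define
$$(R_kg)(t)=Q_{\tau_k(t)}(\mathbb E_kg)(t).$$
These are distinct finite rank operators of norm at most $K$, and $R_0=0$.
Since $\mathbb E_k$ commutes with the pointwise action of $Q_{\tau_k}$, we have
$R_kR_l=R_{\min(k,l)}$. By martingale convergence and dominated convergence,
$R_kg\to g$. So the $R_k$ define an FDD of $Z$. We identify $Y$ with the
constant functions. Then $\int_0^1R_ky=T_ky$ for $y\in Y$.

Apply Proposition~\ref{basis} with the exponents $2$ and $4$ and the numbers
$\ep_k$, to obtain $W\supseteq Z$, $(P_m)$, $(n_k)$ and $\Gamma$. The operator
$\Lambda w=\int_0^1\Gamma w$ is a norm one projection of $W$ onto $Y$. For
$y\in B_Y$ and $n_{k-1}<m\le n_k$, Proposition~\ref{basis}~b) and
\eqref{cesaro} give
\begin{equation}\label{slack}
\|\Lambda P_my\|\le\max\big(\|T_{k-1}y\|,\|T_ky\|\big)+\ep_k\le1-\ep_k .
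\end{equation}
Let $W_X$ be $W$ under the norm
$$|w|=\sup_m\max\Big(\|\Lambda P_mw\|,\frac{\|P_mw\|}{74K}\Big).$$
This norm is uniformly equivalent to that of $W$ and makes the basis monotone,
so a) holds. For $y\in B_Y$ the second term in the maximum is at most $1/2$,
and $\Lambda P_my\to y$. Hence \eqref{slack} shows that $|y|=\|y\|$ on $Y$, and
that $|P_my|\le(1-\ep_k)\|y\|$ if $m\le n_k$. Thus $X\subseteq W_X$
isometrically and b) holds.

To prove c), suppose that $\C$ is equi-convex, $x\in B_X$ and $|P_mx|>1-\eta$,
where $\eta$ is small. We write $o(1)$ for quantities which tend to $0$ with
$\eta$, uniformly in $X$, $x$ and $m$. There is $m'\le m$ with
$\|\Lambda P_{m'}x\|>1-\eta$, say $n_{k-1}<m'\le n_k$. By \eqref{slack},
$\ep_k<\eta$ and $\|T_lx\|>1-2\eta$ for some $l\in\{k-1,k\}$. By
\eqref{cesaro}, $l+1>1/(4\eta)$. Consequently
$$\sum_{j=0}^l\big(1+2^{-j-1}-\|S_jx\|\big)\le1+2\eta(l+1)\le6\eta(l+1),$$
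and the terms of this sum are nonnegative. Let
$r=\lceil\sqrt\eta\,(l+1)\rceil$. Both $1/r$ and $r/l$ are $o(1)$, and there
is $j\in[r,2r)$ with $\|S_jx\|\ge1-6\sqrt\eta$.

Put $y=S_{j+1}x$. Then $\|y\|\le1+o(1)$. Since $S_j(x+y)=2S_jx$, we also have
$\|x+y\|\ge2-o(1)$. By \eqref{near}, $y$ is within $o(1)$ of $X$, and so the
equi-convexity of $\C$ gives $\|x-y\|=o(1)$. For $n>\max I_{j+1}$ we have
$Q_ny=y$, whence $\|x-Q_nx\|\le(1+K)\|x-y\|=o(1)$. Now
$(R_{k-1}x)(t)=Q_{\tau(kt)}x$, and $\tau(kt)>\max I_{j+1}$ outside an interval
of length $(j+2)/k=o(1)$. Therefore $\|x-R_{k-1}x\|_Z=o(1)$. Finally $P_m$
fixes $R_{k-1}x=P_{n_{k-1}}x$, so $|x-P_mx|\le2|x-R_{k-1}x|=o(1)$.
\end{proof}

We turn to the second part of the proof. Placing bases on the branches of a
tree is the method of G.~Schechtman \cite{Sc}, and it also underlies \cite{DF}
and \cite{K1}. The norm below is modelled on that of the James tree space
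\cite{J3}. Our task is to show that it preserves superreflexivity.

\begin{defn}\label{treedef}
A {\em tree} is a countable partially ordered set $T$ in which each set
$\{u:u\le v\}$ is a finite chain. The size of this chain is the {\em level} of
$v$. A {\em segment} is a set $[u,v]=\{t:u\le t\le v\}$ with $u\le v$.

Suppose that a norm $\|\cdot\|_s$ on $\real^s$ is given for each segment $s$.
For $z$ in the space $c_{00}(T)$ of finitely supported functions we write
$\|z\|_s$ for the norm of $z|_s$, and we put $\|z\|_\emptyset=0$. Let
$1<q\le p<\infty$. The norms satisfy {\em $C$-$(p,q)$-estimates} if
\begin{equation}\label{est}
C^{-1}\Big(\sum_i\|z\|_{s_i}^p\Big)^{1/p}\le\|z\|_s
\le C\Big(\sum_i\|z\|_{s_i}^q\Big)^{1/q}
\end{equation}
whenever a segment $s$ is partitioned into segments $s_i$. In that case, for a
finite family $\F$ of pairwise disjoint segments, we set
$$N_\F(z)=\Big(\sum_{s\in\F}\|z\|_s^p\Big)^{1/p},$$
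and we let $Z_T$ be the completion of $c_{00}(T)$ under
$\|z\|=\sup_\F N_\F(z)$.
\end{defn}

Disjoint subsegments of $s$ can be completed to a partition of $s$ by adding
singletons. So the left inequality in \eqref{est} holds for any disjoint
subsegments, and
\begin{equation}\label{sub}
\|z1_{s'}\|_s\le C\|z\|_{s'}\quad\text{for every subsegment $s'$ of $s$}.
\end{equation}
In particular $\|z\|$ is finite on $c_{00}(T)$.

\begin{thm}\label{tree}
Suppose that the norms $\|\cdot\|_s$ satisfy $C$-$(p,q)$-estimates and that the
spaces $(\real^s,\|\cdot\|_s)$ form a uniformly superreflexive family. Then
$Z_T$ is superreflexive.
\end{thm}

The difficulty is that different vectors are normed by different families of
segments. We shall cut each segment into a head, which is shared by many of the
families, and an end, which is shared by few.

Let $\F_1,\dots,\F_M$ be finite families of pairwise disjoint segments. Write
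$$N_j=N_{\F_j},\qquad N(z)=\Big(\frac1M\sum_{l=1}^MN_l(z)^p\Big)^{1/p}\le\|z\|.$$
For $v\in s\in\F_j$ let
$$\rho_j(v)=\frac1M\,\#\{l:[\min s,v]\text{ is contained in a member of }\F_l\}.$$
This function is nonincreasing along each $s\in\F_j$. For $0<\alpha\le1$ we
split $\bigcup\F_j$ into the sets
$$H_j(\alpha)=\{v:\rho_j(v)>\alpha\}\quad\text{and}\quad
E_j(\alpha)=\{v:\rho_j(v)\le\alpha\}.$$

\begin{lem}\label{split}
For all $z\in c_{00}(T)$ and $0<\alpha\le1$,
\begin{itemize}
\item[{a)}] $N_j(z1_{H_j(\alpha)})\le C^2\alpha^{-1/p}N(z)$ for each $j\le M$;
\item[{b)}] $\sum_{j=1}^MN_j(z1_{E_j(\alpha)})^p\le C^p\alpha M\|z\|^p$.
\end{itemize}
\end{lem}

\begin{proof}
a) Fix $j$. The nonempty sets $h=s\cap H_j(\alpha)$, $s\in\F_j$, are disjoint
segments. Each is contained in a member of $\F_l$ for more than $\alpha M$
values of $l$. Thus, by \eqref{est},
$$\alpha M\sum_h\|z\|_h^p\le\sum_{l=1}^M\sum_{s'\in\F_l}\sum_{h\subseteq s'}
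\|z\|_h^p\le C^pMN(z)^p.$$
Now use \eqref{sub}.

b) Call the nonempty sets $e=s\cap E_j(\alpha)$ {\em ends}. They are segments,
and we index them by the pairs $(j,s)$ with $s\in\F_j$. We claim that each
$v\in T$ lies in at most $\alpha M$ ends. The pairs whose ends contain $v$ have
distinct first coordinates. If there are any, choose one of them, $(j,s)$, with
$\min s$ largest. Then $[\min s,v]\subseteq s'$ for each of these pairs
$(l,s')$, so their number is at most $M\rho_j(v)\le\alpha M$.

List the ends so that the levels of their least elements do not decrease. If an
end $e$ meets an earlier end, then that earlier end contains $\min e$. So $e$
meets at most $\lfloor\alpha M\rfloor-1$ earlier ends. We can therefore assign
the ends, one after another, to $\lfloor\alpha M\rfloor$ families of pairwise
disjoint segments. It follows that $\sum_e\|z\|_e^p\le\alpha M\|z\|^p$, and
\eqref{sub} gives b).
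\end{proof}

\begin{proof}[Proof of Theorem~\ref{tree}]
Let $V$ be the $\ell_p$-sum of countably many copies of each of the spaces
$(\real^s,\|\cdot\|_s)$. It is superreflexive. Hence for each $R<\infty$ there
is an integer $n=n(R)\ge2$ for which no $y_1,\dots,y_n\in B_V$ and
$g_1,\dots,g_n\in RB_{V^*}$ satisfy
\begin{equation}\label{triangle}
g_j(y_i)\ge\tfrac14\ \text{ for } i<j,\qquad
g_j(y_i)\le-\tfrac14\ \text{ for } i>j.
\end{equation}
Indeed, otherwise an ultrapower of $V$ would admit infinite bounded sequences
satisfying \eqref{triangle}. The two iterated limits of $g_j(y_i)$ along a free
ultrafilter would then differ, which is impossible in a reflexive space.

Choose $L\in\nat$ with $CL^{1/q-1}\le1/8$. Put $\alpha_1=1$. For $k=1,\dots,L$
in turn, let $n_k=n(C^2\alpha_k^{-1/p})$ and choose $0<\alpha_{k+1}<\alpha_k$
with
\begin{equation}\label{alpha}
(8C)^p\alpha_{k+1}L^2n_k^2<1.
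\end{equation}
Let $M=L\max_kn_k$.

Suppose that $Z_T$ is not superreflexive. By (D) there are
$x_1,\dots,x_M\in c_{00}(T)$ of norm at most $1$ and families
$\F_1,\dots,\F_M$ with $N_j(\sum_{i\le j}x_i-\sum_{i>j}x_i)>M-\frac12$. By the
Hahn--Banach theorem there is a linear functional $f_j$ with $|f_j|\le N_j$
whose value at this signed sum exceeds $M-\frac12$. Since $|f_j(x_i)|\le1$,
\begin{equation}\label{half}
f_j(x_i)>\tfrac12\ \text{ for } i\le j,\qquad
f_j(x_i)<-\tfrac12\ \text{ for } i>j.
\end{equation}

For $k\le L$ let $B_{j,k}=H_j(\alpha_{k+1})\setminus H_j(\alpha_k)$ and
$f_{j,k}(z)=f_j(z1_{B_{j,k}})$. Each $s\in\F_j$ is partitioned into the sets
$s\cap B_{j,k}$, $k\le L$, and $s\cap E_j(\alpha_{L+1})$, and these are
segments or empty. If $z_1,\dots,z_L\in c_{00}(T)$ have norm at most $1$, then
\eqref{est} and Minkowski's inequality give
\begin{align*}
\sum_{k=1}^Lf_{j,k}(z_k)\le N_j\Big(\sum_kz_k1_{B_{j,k}}\Big)
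&\le C\Big(\sum_{s\in\F_j}\Big(\sum_k\|z_k\|_{s\cap B_{j,k}}^q\Big)^{p/q}\Big)^{1/p}\\
&\le C\Big(\sum_k\Big(\sum_{s\in\F_j}\|z_k\|_{s\cap B_{j,k}}^p\Big)^{q/p}\Big)^{1/q}
\le CL^{1/q}.
\end{align*}
So $\sum_k\|f_{j,k}\|\le L/8$ for every $j$. Hence there are $k\le L$ and
$I\subseteq\{1,\dots,M\}$ with $\#I\ge M/L\ge n_k$ such that
$\|f_{j,k}\|\le1/8$ for all $j\in I$. Fix this $k$ and write
$$f_j=g_j+f_{j,k}+h_j,\qquad g_j(z)=f_j(z1_{H_j(\alpha_k)}),\qquad
h_j(z)=f_j(z1_{E_j(\alpha_{k+1})}).$$

Call an ordered pair $(i,j)$ of distinct elements of $I$ {\em bad} if
$|h_j(x_i)|>1/8$. By Lemma~\ref{split}~b),
$\sum_{i,j}|h_j(x_i)|^p\le C^p\alpha_{k+1}M^2$. So there are at most
$(8C)^p\alpha_{k+1}M^2$ bad pairs. A uniformly chosen $n_k$-element subset of
$I$ contains a given pair with probability at most $(n_kL/M)^2$. By
\eqref{alpha}, some such subset $I'$ contains no bad pair. From \eqref{half} we
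conclude that, for $i,j\in I'$,
$$g_j(x_i)>\tfrac14\ \text{ if } i<j,\qquad g_j(x_i)<-\tfrac14\ \text{ if } i>j.$$

The linear map $\Phi z=(M^{-1/p}z|_s)_{l\le M,\,s\in\F_l}$ takes $c_{00}(T)$
into $V$, and $\|\Phi z\|=N(z)\le\|z\|$. By Lemma~\ref{split}~a) and the
Hahn--Banach theorem, $g_j=\tilde g_j\circ\Phi$ for some $\tilde g_j\in V^*$ of
norm at most $C^2\alpha_k^{-1/p}$. The vectors $\Phi x_i$ and the functionals
$\tilde g_j$, for $i,j\in I'$, satisfy \eqref{triangle}. This contradicts the
choice of $n_k$.
\end{proof}

Our last preparation is a renorming lemma which prescribes the norm on a given
set of vectors. As is usual in convex extension problems, we take a supremum of
supporting functions.

\begin{lem}\label{renorm}
Let $Z$ be a superreflexive space with a basis, with partial sum projections
$(\Pi_n)$. Let $(z_a,f_a)_{a\in A}$ be a nonempty bounded family in
$Z\times Z^*$, closed under $(z,f)\mapsto(-z,-f)$, such that $f_a(z_a)=1$ and
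$f_a(\Pi_nz_{a'})\le1$ for all $a,a'\in A$ and $n\in\nat$.
\begin{itemize}
\item[{a)}] $Z$ has an equivalent norm in which the basis is monotone and every
$z_a$ has norm one.
\item[{b)}] This norm can be chosen uniformly convex, provided that for every
$\ep>0$ there is $\eta>0$ so that for all $a$, $a'$ and $n$,
\begin{equation}\label{exposed}
f_a(\Pi_nz_{a'})>1-\eta\quad\text{implies}\quad
\|\Pi_nz_{a'}-z_a\|+\|z_{a'}-\Pi_nz_{a'}\|<\ep .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
For a) take $|z|=\sup_n\max(\sup_a|f_a(\Pi_nz)|,c\|\Pi_nz\|)$, where $c>0$ is
so small that $c\|\Pi_nz_a\|\le1$ for all $a$ and $n$.

For b) we may assume by (F) that $\|\cdot\|$ is uniformly convex and that the
basis is monotone. Let $R=2\sup_a\|z_a\|$. For $t>0$ let $\eta(t)$ be the
infimum of $1$ and of all numbers $1-f_a(\Pi_nz_{a'})$ for which at least one
of the two norms in \eqref{exposed} is at least $t$. The function $\eta$ is
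positive and nondecreasing. Hence
$$\w(t)=R^{-2}\int_0^tu\,\eta(u)\,du$$
is strictly convex, strictly increasing and unbounded, and $\w(t)\le\eta(t)/2$
for $0<t\le R$. Define
$$\psi_{a,n}(z)=f_a(\Pi_nz)+\w(\|\Pi_nz-z_a\|)+\w(\|z-\Pi_nz\|),\qquad
\Psi=\sup_{a,n}\psi_{a,n}.$$
The function $\Psi$ is convex, even and bounded on bounded sets, and
$\Psi(0)\le1/2$. Averaging the terms belonging to $(z_a,f_a)$ and $(-z_a,-f_a)$
and letting $n\to\infty$ gives $\Psi(z)\ge\w(\|z\|)$. So $B=\{\Psi\le1\}$ is
the unit ball of an equivalent norm $|\cdot|$.

The choice of $\w$ gives $\psi_{a,n}(z_{a'})\le1$, while $\psi_{a,n}(z_a)\to1$
as $n\to\infty$. Thus $\Psi(z_a)=1$. As $\Psi$ is convex and $\Psi(0)<1$, this
means that $|z_a|=1$. Also $\psi_{a,n}(\Pi_kz)\le\psi_{a,\min(n,k)}(z)$. So
$\Pi_kB\subseteq B$, and the basis is monotone for $|\cdot|$.

The function $\varphi=\w(\|\cdot\|)$ is uniformly convex on bounded sets. To
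see this, let $(u_i)$ and $(v_i)$ be bounded sequences with
$\varphi(u_i)+\varphi(v_i)-2\varphi((u_i+v_i)/2)\to0$. Along any subsequence on
which $\|u_i\|$, $\|v_i\|$ and $\|u_i+v_i\|/2$ converge, the three limits
coincide, because $\w$ is strictly convex and strictly increasing. The uniform
convexity of $\|\cdot\|$ then gives $\|u_i-v_i\|\to0$.

Now let $z,z'\in B$ with $\|z-z'\|\ge\ep$, and let $u=(z+z')/2$. For each $n$,
one of $\Pi_n(z-z')$ and $(I-\Pi_n)(z-z')$ has norm at least $\ep/2$. Hence
$\psi_{a,n}(u)\le1-\theta$ for all $a$ and $n$, where $\theta>0$ depends only
on $\ep$. Therefore
$$\Psi((1+t)u)\le(1-t)(1-\theta)+t\sup_{2B}\Psi\le1$$
for some $t\in(0,1)$ depending only on $\ep$. That is, $|u|\le1/(1+t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
In both a) and b) the condition on $\C$ is clearly necessary. For the converse
let $\C$ be nonempty and uniformly superreflexive. Replacing each $X$ by
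$X\oplus_2\ell_2$, which preserves either hypothesis by (B), we may assume that
its members are infinite dimensional.

Let $W_X$ be given by Theorem~\ref{central}. We normalize its basis and regard
$W_X$ as the completion of $c_{00}$ under a norm $|\cdot|_X$. Then $P_m$ takes
its values in the same space $\real^m$ for every $X$. By
Theorem~\ref{central}~b) we can choose rational numbers $\gamma_m(X)>0$ with
\begin{equation}\label{gap}
|P_mx|_X\le1-2\gamma_m(X)\quad\text{for }x\in B_X .
\end{equation}

There are countable partitions $\T_1,\T_2,\dots$ of $\C$ into nonempty cells,
each refining the preceding one, with the following property. If $X$ and $X'$
lie in the same cell of $\T_m$, then $\gamma_m(X)=\gamma_m(X')=:\gamma$ and
\begin{align}
&|y|_X\le(1+\gamma)|y|_{X'}\quad\text{for all }y\in\real^m,\label{close1}\\
&\text{for each $x'\in B_{X'}$ there is $x''\in B_X$ with }
|P_mx''-P_mx'|_X\le\gamma.\label{close2}
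\end{align}
Indeed, the norms on $\real^m$ form a separable metric space under
$\sup_{y\ne0}|\log(|y|/|y|')|$. The sets $P_mB_X$ are compact, and the compact
subsets of $\ell_1^m$ form a separable space under the Hausdorff metric. Also
the $\ell_1$-norm dominates every $|\cdot|_X$. So we may first split $\C$
according to the value of $\gamma_m$, and then into countably many pieces of
small diameter in both metrics.

Let $T$ be the disjoint union of the $\T_m$. For $u\in\T_l$ and $v\in\T_m$ put
$u\le v$ if $l\le m$ and $u\supseteq v$. Each $X$ determines a branch
$b_X=\{t_m(X):m\in\nat\}$, where $X\in t_m(X)\in\T_m$. Define
$\pi_X:c_{00}(T)\to c_{00}$ by $\pi_Xz=(z(t_m(X)))_m$. Let
$\iota_X:c_{00}\to c_{00}(T)$ be the right inverse of $\pi_X$ whose values are
supported on $b_X$.

For each segment $s$ choose a space $X_s$ in the cell $\max s$, and put
$\|z\|_s=|\pi_{X_s}(z1_s)|_{X_s}$. By \eqref{close1},
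\begin{equation}\label{two}
\tfrac12|\pi_X(z1_s)|_X\le\|z\|_s\le2|\pi_X(z1_s)|_X
\quad\text{whenever }s\subseteq b_X .
\end{equation}
Let $p$, $q$ and $C_0$ be given by (C) for the $\ell_2$-sum of the spaces
$W_X$. Block sequences of a monotone basis are monotone, so \eqref{two} shows
that the norms $\|\cdot\|_s$ satisfy $C$-$(p,q)$-estimates with $C=2C_0$. Each
$(\real^s,\|\cdot\|_s)$ is isometric to a subspace of $W_{X_s}$. By
Theorem~\ref{tree}, $Z=Z_T$ is superreflexive.

By \eqref{two}, $|\pi_Xz|_X\le2\|z\|$. A segment meets $b_X$ in a segment or
not at all. So \eqref{sub}, \eqref{two} and (C) give
$$N_\F(\iota_Xw)\le C\Big(\sum_{s\in\F}\|\iota_Xw\|_{s\cap b_X}^p\Big)^{1/p}
\le C^2|w|_X .$$
Thus $\pi_X$ and $\iota_X$ extend to uniformly bounded operators between $Z$
and $W_X$, and $\pi_X\iota_X$ is the identity.

Enumerate $T$ as $v_1,v_2,\dots$ so that each node comes after its
predecessors, and let $\Pi_n$ be restriction to $\{v_1,\dots,v_n\}$. This set
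meets each segment in a subsegment or not at all, so $\|\Pi_n\|\le C$ by
\eqref{sub}. Hence the unit vectors, in this order, form a basis of $Z$.

Let $A$ be the set of triples $a=(X,x,x^*)$ with $X\in\C$, $x\in S_X$,
$x^*\in S_{W_X^*}$ and $x^*(x)=1$. Put $z_a=\iota_Xx$ and $f_a=x^*\circ\pi_X$.
This family is bounded and closed under change of sign, and $f_a(z_a)=1$.

Let $a=(X,x,x^*)$ and $a'=(X',x',x'^*)$ belong to $A$, and let $n\in\nat$. The
set $b_X\cap b_{X'}\cap\{v_1,\dots,v_n\}$ consists of the first $m$ nodes of
both branches, for some $m\ge0$. If $m=0$, then $f_a(\Pi_nz_{a'})=0$. Otherwise
$X$ and $X'$ lie in the same cell of $\T_m$. With $\gamma=\gamma_m(X)$,
\eqref{close1} and \eqref{gap} then give
\begin{equation}\label{pairing}
f_a(\Pi_nz_{a'})=x^*(P_mx')\le|P_mx'|_X\le|P_mx'|_{X'}+\gamma\le1-\gamma .
\end{equation}
So Lemma~\ref{renorm}~a) applies. In the resulting norm the basis is monotone,
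and each $\iota_X$ maps $S_X$ into the unit sphere, so it is an isometry on
$X$. This proves a).

For b) suppose that $\C$ is equi-convex. We must verify \eqref{exposed}. Assume
that $f_a(\Pi_nz_{a'})>1-\eta>0$, and again write $o(1)$ for quantities tending
to $0$ with $\eta$, uniformly in all other data. By \eqref{pairing},
$\gamma<\eta$ and $|P_mx'|_{X'}>1-2\eta$. Choose $x''\in B_X$ by
\eqref{close2}. Then $x^*(P_mx'')>1-2\eta$. Theorem~\ref{central}~c) yields
$$|x'-P_mx'|_{X'}=o(1)\quad\text{and}\quad|x''-P_mx''|_X=o(1).$$
It follows that $x^*(x+x'')\ge2-o(1)$. By equi-convexity $|x-x''|_X=o(1)$, and
hence $|x-P_mx'|_X=o(1)$. The vector $u=\iota_XP_mx'=\iota_{X'}P_mx'$ is
therefore within $o(1)$ of both $z_a$ and $z_{a'}$. Since $\Pi_nu=u$, it is
also within $o(1)$ of $\Pi_nz_{a'}$. This gives \eqref{exposed}, and
Lemma~\ref{renorm}~b) completes the proof.
\end{proof}

\begin{remark}
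The proof of Theorem~\ref{power} applies to any class of superreflexive spaces
which contains $\ell_2$ and is stable under isomorphisms, subspaces, duals,
finite direct sums and the operations $X\mapsto L_r(X)$, $1<r<\infty$. For
example, every separable UMD space is isomorphic to a subspace of a UMD space
with a basis, and also to a quotient of such a space.
\end{remark}

Write $\rho_X$ for the modulus of smoothness of $X$. Applying
Theorem~\ref{mainthm}~b) to the class of duals and taking adjoints, we obtain a
statement about quotients.

\begin{cor}
Let $\C$ be a class of separable Banach spaces with
$\sup_{X\in\C}\rho_X(t)/t\to0$ as $t\to0$. Then there is a uniformly smooth
space with a monotone basis which has every member of $\C$ as an isometric
quotient.
\end{cor}

The proof of Theorem~\ref{tree} does not keep track of power types, so we do
not know whether Theorems~\ref{mainthm} and \ref{power} can be combined.

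\begin{prob}
Fix $p\ge2$ and $c>0$. Is there a separable space with modulus of convexity of
power type $p$ which contains an isomorphic copy of every separable space
satisfying \eqref{pconvex}?
\end{prob}

\end{document}
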